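\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cha}{\operatorname{char}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Fields over which some $p$-group is not a Galois group]
{Fields over which some $p$-group\\ is not a Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q>1$ be a power of a prime $p$, and let $F$ be a field containing a
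primitive $q$th root of unity. We show that either every finite $p$-group
generated by elements of order dividing $q$ is a Galois group over $F$, or
finitely many valuations detect all but finitely many $p$th power classes of
$F$. For $q=2$ this applies to every field of characteristic not $2$. We
also show that every finite $p$-group is a Galois group over every Hilbertian
field containing a primitive $2p$th root of unity. For fields containing
all $p$-power roots of unity, we determine the possible classes of
realizable $p$-groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $F$ be a field. This paper is concerned with the
question of which finite $p$-groups are Galois groups over $F$. If
$\cha F=p$, only the number of generators matters ([Wi]). If $\cha F\ne p$,
many ``automatic realizability'' theorems are known for particular groups
and families of groups (see [Je] and the survey [MZ]). Gao, Leep,
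Min\'a\v{c} and Smith [GLMS] connected such theorems with valuation theory:
the absence of two specific groups, of orders $32$ and $64$, characterizes
rigid fields, and rigid elements come from valuations. We show that the
absence of a group of any size forces valuations to exist. Suppose that $F$
contains a primitive $q$th root of unity, where $q>1$ is a power of $p$.
\emph{Then some finite $p$-group generated by elements of order dividing $q$
fails to be a Galois group over $F$ if and only if $F$ has finitely many
valuations, with value groups $\Gamma_j$, such that
$\dot F/\dot F^p\to\bigoplus_j\Gamma_j/p\Gamma_j$ has finite kernel}
(Theorem \ref{main}). For example, if $\cha F\neq2$ and $F$ has finite
transcendence degree and infinitely many square classes, then every finite
$2$-group generated by involutions is a Galois group over $F$. Pstr\k{a}gowski
[Ps] has recently proved the Elementary Type Conjecture, which describes the
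maximal pro-$p$ Galois group when $\dot F/\dot F^p$ is finite. Our theorem
needs no finiteness assumption, and its proof reduces the automatic
realizability of the groups above to the case he treats. For fields with all
$p$-power roots of unity we obtain a complete description of the classes of
realizable $p$-groups (Theorem \ref{classes}). Over such fields a single
group of class at most $2$ automatically realizes every $p$-group on $n$
generators (Theorem \ref{auto}).

It is conjectured that every finite group is a Galois group over every
Hilbertian field (see [DD]). For $p$-groups this is known when the group is
semiabelian ([De]), when the field is global (Scholz, Reichardt and
Shafarevich; see [NSW], IX.6), and when the field is large ([Po]). \emph{We
prove it for all finite $p$-groups and all Hilbertian fields containing a
primitive $2p$th root of unity} (Theorem \ref{hilbert}). The proof does not
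give regular realizations over $\Q$. It shows that either the constants of
the field already realize the group, or they have so few $p$th power classes
that Ramsey's theorem produces a regular realization.

Section 2 fixes notation and proves the combinatorial lemma on which the
paper rests. Section 3 applies it to algebraic extensions of global fields,
and section 4 to covers of the line. In section 5 we construct valuations.
The main theorems are proved in section 6, and section 7 treats fields
containing all $p$-power roots of unity.

\section{Notation, terminology and preliminaries}

Apart from certain residue fields in Lemma \ref{wild}, the fields whose
Galois groups we study have characteristic different from $p$ and contain
$\mu_p$. The letter $q$ denotes a power of $p$ with $q>1$. We write
$\dot F=F\setminus\{0\}$ and $V_F=\dot F/\dot F^p$, and $G_F$ is the Galois
group of the maximal $p$-extension of $F$. For a pro-$p$ group $G$ put
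$H^i(G)=H^i(G,\Fp)$ and $d(G)=\dim H^1(G)$. We identify $H^1(G_F)$ with
$V_F$. By the Merkurjev--Suslin theorem [MS],
\[ K_2F/p\cong H^2(G_F)\cong\Br(F)[p]. \]
The cup product is written $(a,b)$, and $a,b$ are \emph{orthogonal} if
$(a,b)=0$. Standard facts on pro-$p$ groups and on global fields can be found
in [NSW].

A finite group \emph{occurs} over $F$ if it is a Galois group over $F$. A
group that occurs over a relatively algebraically closed subfield of $F$, or
over the residue field of a henselian valuation on $F$, occurs over $F$. A
finite $p$-group is \emph{of type $q$} if it is generated by elements of
order dividing $q$. It then has a minimal generating set of such elements.

Let $\dim F$ be the transcendence degree of $F$ over its prime field,
increased by $1$ if $\cha F=0$. If $\dim F<\infty$, a nontrivial valuation
on $F$ has a value group of finite rational rank and a residue field of
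smaller dimension. Suppose $L$ is henselian, with residue field $\kappa$ of
characteristic not $p$ and value group $\Gamma$, and that
$s=\dim\Gamma/p\Gamma$ is finite. Then we have an exact sequence and an
isomorphism
\begin{equation}\label{tame}
0\to V_\kappa\to V_L\to\Gamma/p\Gamma\to0,\qquad
G_L\cong\Z_p^s\rtimes G_\kappa,
\end{equation}
where $G_\kappa$ acts by the cyclotomic character. See [EP] and [Ef].

Let $\cF_n$ be the free pro-$p$ group on $x_1,\dots,x_n$. For a given $\nu$,
let $\Lambda_n$ be the algebra $\Fp\langle X_1,\dots,X_n\rangle$ of
noncommutative polynomials modulo the words of length $\geq\nu$. The Magnus
expansion $\cF_n\to\Lambda_n^\times$ sends $x_i$ to $1+X_i$. Pairwise
disjoint nonempty subsets $B_1,\dots,B_m$ of $\{1,\dots,n\}$ will be called
\emph{blocks}. They define a \emph{block map} $\beta:\Lambda_n\to\Lambda_m$,
which sends $X_i$ to $X_k$ if $i\in B_k$ and to $0$ if $i$ lies in no block.
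The corresponding epimorphism $\cF_n\to\cF_m$ is also denoted by $\beta$.

\begin{Lem}\label{ramsey}
Given $c,m,\nu$, there is an integer $n$ with the following property. For
any elements $f_{ij}\in\Lambda_n$ $(0\le i\le n$, $1\le j\le c)$ there are
blocks $B_1,\dots,B_m$ such that
\begin{enumerate}
\item each $\beta(f_{0j})$ is constant,
\item for $i\in B_k$, each $\beta(f_{ij})$ is a polynomial in $X_k$ alone.
\end{enumerate}
\end{Lem}

\begin{proof}
Color each set $I\subseteq\{1,\dots,n\}$ of size at most $\nu$ as follows.
List the coefficients, in the $f_{ij}$ with $i\in I\cup\{0\}$, of all words
whose indices lie in $I$, and renumber $I$ increasingly as $1,\dots,|I|$.
The number of colors does not depend on $n$. Let $M\ge\nu$ be a power of $p$.
For large $n$, Ramsey's theorem gives a set $H$ of size $mM$ in which the
color of a subset depends only on its size. Cut $H$ into consecutive blocks
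$B_1,\dots,B_m$ of size $M$.

Let $i\in H\cup\{0\}$, and let $w\in\Lambda_m$ be a word involving a letter
$X_l$ with $i\notin B_l$. The coefficient of $w$ in $\beta(f_{ij})$ is the
sum of the coefficients in $f_{ij}$ of the words mapping to $w$. Sort these
words by the set $J$ of their indices that lie in $B_l$. We have $0<|J|<M$.
Since $B_l$ is an interval of $H$ not containing $i$, the contribution of $J$
depends only on $|J|$. As $p$ divides $\binom M{|J|}$, the total is $0$.
\end{proof}

\begin{Cor}\label{relations}
Let $P$ be a finite $p$-group generated by $g_1,\dots,g_d$, with $g_k^q=1$.
Given $c$, there is an integer $n$ with the following property. Let
$r_{ij}\in\cF_n$ $(0\le i\le n$, $1\le j\le c)$, and suppose that each
$r_{ij}$ with $i\geq1$ has the form
\[ x_i^{-1}hx_i^{a}h^{-1},\qquad h\in\cF_n,\quad a\in1+q\Z_p. \]
Then there are blocks $B_1,\dots,B_d$ such that all $r_{ij}$ lie in the
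kernel of the epimorphism $\varphi:\cF_n\to P$ which sends $x_i$ to $g_k$ for
$i\in B_k$ and sends the remaining $x_i$ to $1$.
\end{Cor}

\begin{proof}
Choose $\nu$ so that the $\nu$th power of the augmentation ideal of $\Fp[P]$
is zero. Apply Lemma \ref{ramsey} to the Magnus expansions $f_{ij}$ of the
$r_{ij}$. We obtain $\varphi(r_{ij})$ from $\beta(f_{ij})$ by substituting
$g_k-1$ for $X_k$. Hence $\varphi(r_{0j})=1$. If $i\in B_k$, then
$\varphi(r_{ij})$ does not change when we replace each $g_l$, $l\ne k$, by
$1$. So it equals $g_k^{a-1}=1$. If $i\ge1$ lies in no block, then
$\varphi(x_i)=1$ and again $\varphi(r_{ij})=1$.
\end{proof}

\begin{Cor}\label{few}
For each finite $p$-group $P$ and each $c$ there is an integer $n(P,c)$ such
that $P$ is a quotient of every pro-$p$ group $G$ with $\dim H^2(G)\le c$ and
$n(P,c)\le d(G)\leq\infty$.
\end{Cor}

\begin{proof}
A minimal presentation of $G$ needs at most $c$ relations. Set all but $n$ of
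the generators equal to $1$, and apply Corollary \ref{relations} with the
resulting relations as the $r_{0j}$ and the other $r_{ij}$ trivial.
\end{proof}

\section{$p$-groups as Galois groups over algebraic fields}

The following proof is a version of Shafarevich's method of shrinking
([NSW], IX.6). What we need from it is that the integer $N$ does not depend
on the field.

\begin{Prop}\label{global}
For each finite $p$-group $P$ there is an integer $N$ with the following
property. Let $E$ be a global field and $\Sigma$ a set of $N$ places of $E$.
Assume that either
\begin{enumerate}
\item[(a)] the places in $\Sigma$ are nonarchimedean, or
\item[(b)] $p=2$, the places in $\Sigma$ are real, and $P$ is of type $2$.
\end{enumerate}
Then there is a homomorphism $G_E\to P$ under which the images of the groups
$G_{E_v}$, $v\in\Sigma$, generate $P$.
\end{Prop}

\begin{proof}
Let $\Pi_n=\cF_n$ in case (a). In case (b) let $\Pi_n$ be the quotient of
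$\cF_n$ by the relations $x_i^2=1$. Let $Q_{n,k}$ be the quotient of $\Pi_n$
by the $k$th term of its Zassenhaus filtration, so that $Q_{n,1}=1$ and
$Q_{n,2}=\Fp^n$. The kernel $Z_{n,k}$ of $Q_{n,k+1}\to Q_{n,k}$ is central
and elementary abelian. In case (a), the Magnus expansion embeds $Z_{n,k}$
in the space $(\Fp^n)^{\otimes k}$ of homogeneous polynomials of degree $k$.
In case (b), $Z_{n,k}$ is a quotient of the group of case (a). These maps
commute with block maps.

Choose $d\geq 1$ and $\nu\geq2$ so that $P$ is a quotient of $Q_{d,\nu}$. Let
$e\ge\nu$ be a power of $p$. Every $Q_{n,\nu}$ has exponent dividing $e$. Put
$n_\nu=d$, and for $k<\nu$ let $n_k$ be the integer that Lemma \ref{ramsey}
assigns to the triple $(4,n_{k+1},2k+1)$. Put $N=n_1$.

Fix a finite set $\Sigma'$ of places, disjoint from $\Sigma$, whose
decomposition groups generate $\gal(E(\mu_e)/E)$. For $k=1,\dots,\nu$ we
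construct $\varphi_k:G_E\to Q_{n_k,k}$ such that
\begin{enumerate}
\item[(i)] the restriction of $\varphi_k$ to each $G_{E_v}$ lifts to
$Q_{n_k,\nu}$,
\item[(ii)] the images of the $G_{E_v}$, $v\in\Sigma$, generate $Q_{n_k,k}$,
\item[(iii)] $\varphi_k$ is trivial on $G_{E_v}$ for $v\in\Sigma'$.
\end{enumerate}
We begin with $\varphi_1=1$. Suppose $\varphi_k$ is given, and write
$n=n_k$ and $Z=Z_{n,k}$.

Choose local lifts $\psi_v:G_{E_v}\to Q_{n,k+1}$ of $\varphi_k$ that lift
further to $Q_{n,\nu}$, with $\psi_v=1$ for $v\in\Sigma'$. If $k=1$, choose
them as follows. At the $i$th place of $\Sigma$, let $\psi_v$ be unramified
with Frobenius image $x_i$ in case (a), and let it send complex conjugation
to $x_i$ in case (b). At the other places let $\psi_v=1$. For every $k$, the
images of the $\psi_v$ with $v\in\Sigma$ then generate $Q_{n,k+1}$.

By the Hasse principle for $\Br(E)$, the map $\varphi_k$ has a lift
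$\psi:G_E\to Q_{n,k+1}$. We take $\psi=1$ if $k=1$; otherwise $\psi$ is onto.
Let $y_1,\dots,y_n\in V_E$ be the coordinates of the map $G_E\to Q_{n,2}$
induced by $\psi$. Let $S\supseteq\Sigma\cup\Sigma'$ be a finite set
containing the archimedean places, those above $p$, and those where $\psi$
ramifies. For $v\in S$ write $\psi_v=\varepsilon_v\cdot\psi|_{G_{E_v}}$, with
$\varepsilon_v\in V_{E_v}\otimes Z$. Let $\eta_1,\eta_2\in V_E$ span
$H^1(\gal(E(\mu_e)/E))$. The local pairings, which have values in $\Fp$,
give four tensors
\[
\sum_{v\in S}(\eta_l,\varepsilon_v)_v\in Z\quad(l=1,2),\qquad
\sum_{v\in S}(\varepsilon_v,\varepsilon_v)_v\in Z\otimes Z,
\]
\[
\sum_{i=1}^nX_i\otimes\sum_{v\in S}(y_i,\varepsilon_v)_v\in\Fp^n\otimes Z.
\]
They are represented by homogeneous polynomials of degrees between $1$ and
$2k$. By Lemma \ref{ramsey}(1), some block map with $n_{k+1}$ blocks
annihilates all four. Compose $\psi$ and the $\psi_v$ with this map, and
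keep the same notation. Now $n=n_{k+1}$ and the four tensors are zero.

Let $L$ be the field cut out by $\psi$. The $y_i$ span $H^1(\gal(L/E))$.
By (iii) they are trivial at $\Sigma'$, so $L\cap E(\mu_e)=E$. Therefore
$H^1(\gal(L(\mu_e)/E))$ is spanned by the $y_i$ and the $\eta_l$.

Let $z_1,\dots,z_s$ be a basis of $Z$, and write
$\varepsilon_v=\sum_j\varepsilon_{j,v}\otimes z_j$. We choose successively
$b_j\in V_E$ and places $w_j\notin S_j=S\cup\{w_1,\dots,w_{j-1}\}$ such that
\begin{itemize}
\item $w_j$ splits completely in
$M_j=L(\mu_e,\sqrt[p]{b_1},\dots,\sqrt[p]{b_{j-1}})$,
\item $b_j$ equals $\varepsilon_{j,v}$ at $v\in S$, is trivial at
$w_1,\dots,w_{j-1}$, and is unramified outside $S_{j+1}$.
\end{itemize}
Let $W_j\subseteq V_E$ be the finite group of classes unramified outside
$S_j$. The functional $\lambda(a)=\sum_{v\in S}(a,\varepsilon_{j,v})_v$ on
$W_j$ vanishes on the $y_i$, on the $\eta_l$ and on $b_1,\dots,b_{j-1}$,
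because the four tensors vanish. These classes span $H^1(\gal(M_j/E))$. By
Chebotarev's theorem there is thus a place $w_j\notin S_j$, completely split
in $M_j$, with $a(\mathrm{Frob}_{w_j})=\lambda(a)$ for all $a\in W_j$. By
Poitou--Tate duality, the image of $W_{j+1}$ in
$\bigoplus_{v\in S_{j+1}}V_{E_v}$ is its own orthogonal complement. Hence
$b_j$ exists provided that $\lambda(a)=0$ for each $a\in W_{j+1}$ which is
trivial at $w_j$. Such an $a$ lies in $W_j$, and
$\lambda(a)=a(\mathrm{Frob}_{w_j})=0$.

Put $\varphi_{k+1}=\psi\cdot\prod_jz_j^{b_j}$. At $v\in S$ this map equals
$\psi_v$, which gives (ii), (iii), and (i) for $v\in S$. At $w_j$ it equals
$z_j^{b_j}$. Since $\mu_e\subseteq E_{w_j}$, the local character $b_j$ lifts
to $\Z/e\Z$, so (i) holds at $w_j$. At the remaining places $\varphi_{k+1}$
is unramified, and (i) is clear. Finally, compose $\varphi_\nu$ with
$Q_{d,\nu}\to P$.
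\end{proof}

\begin{Thm}\label{algebraic}
Let $K$ be an algebraic extension of a global field, with $V_K$ infinite,
and let $P$ be a finite $p$-group. Assume that $K$ has only finitely many
orderings, or that $P$ is of type $2$. Then $P$ occurs over $K$.
\end{Thm}

\begin{proof}
For a place $v$ of $K$, let $K_v$ be the union of the completions $E_v$ of
the global subfields $E$ of $K$. Let $\Sigma_K$ be the set of $v$ with
$\Br(K_v)[p]\ne0$. These groups have order $p$. The map
$\Br(K)[p]\to\prod_v\Br(K_v)[p]$ is injective. Indeed, for a nonzero class,
the sets of places at which it is nonzero over the sufficiently large $E$
form an inverse system of nonempty finite sets. So if $\Sigma_K$ is finite,
then $H^2(G_K)$ is finite and Corollary \ref{few} applies.

If $\Sigma_K$ is infinite, choose $N$ of its places satisfying (a) or (b) of
Proposition \ref{global}. Choose $E\supseteq\mu_p$ so large that these places
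are distinct on $E$ and each $K_v/E_v$ has degree prime to $p$. The maps
$V_{E_v}\to V_{K_v}$ are then injective. For the homomorphism of Proposition
\ref{global}, the map $H^1(P)\to\bigoplus_vV_{E_v}$ is injective. Hence so is
$H^1(P)\to V_K$, and $G_K\to P$ is onto.
\end{proof}

\section{$p$-groups as Galois groups of covers of the line}

\begin{Prop}\label{cover}
Let $K$ be an infinite field with $V_K$ finite. Let $P$ be of type $q$, let
$d=d(P)$, and put $K'=K(\mu_q)$. There is an integer $n$ with the following
property. Let $f_1,\dots,f_n\in K[t]$ be distinct monic irreducible
polynomials with $K[t]/(f_i)\cong K'$. Then
$Y=\operatorname{Spec}K[t,1/f_1\cdots f_n]$ has a geometrically connected
\'etale Galois cover with group $P$, whose maximal elementary abelian subcover
is given by the $p$th roots of functions
\[ c_k\prod_{i\in B_k}f_i^{e_i},\qquad k=1,\dots,d. \]
Here $B_1,\dots,B_d$ are blocks, $c_k\in\dot K$, and $p\nmid e_i$.
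\end{Prop}

\begin{proof}
Let $g_1,\dots,g_d$ generate $P$, with $g_k^q=1$. Take $n$ from Corollary
\ref{relations}, with $c=d(G_K)[K':K]$.

Let $\Pi$ be the maximal pro-$p$ quotient of the geometric fundamental group
of $Y$. It is free, since $Y$ is an affine curve. By Kummer theory, any
choice of one inertia generator $x_y$ at each root $y$ of $f_1\cdots f_n$ is
a basis of $\Pi$. A rational point of $Y$ splits the map
$\pi_1(Y)\to\gal(K^{\rm sep}/K)$, and so gives an action of
$\gal(K^{\rm sep}/K)$ on $\Pi$. An element $\gamma$ carries inertia
generators at $y$ to inertia generators at $\gamma y$. If $\gamma y=y$, it
carries $x_y$ to a conjugate of $x_y^{\theta(\gamma)}$, where $\theta$ is the
cyclotomic character. The action on the Frattini quotient of $\Pi$ therefore
factors through the $p$-group $\gal(K'/K)$. It follows that the image
$\Delta$ of $\gal(K^{\rm sep}/K)$ in $\operatorname{Aut}\Pi$ is a pro-$p$
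group. So $\Delta$ is generated by the images of $d(G_K)$ elements $\gamma$.

For each $i$ fix a root $y_i$ of $f_i$ and a generator $x_{y_i}$. For each
root $y$ of $f_i$ choose $\gamma_y$ with $\gamma_yy_i=y$, taking
$\gamma_{y_i}=1$, and put $x_y=\gamma_y(x_{y_i})$. The element
$\gamma_{\gamma y}^{-1}\gamma\gamma_y$ fixes $y_i$, hence fixes $\mu_q$. Thus
$\gamma(x_y)$ is conjugate to $x_{\gamma y}^a$ for some $a\in1+q\Z_p$.

Let $\rho:\Pi\to\cF_n$ send $x_y$ to $x_i$ whenever $f_i(y)=0$. As $\gamma$
runs through the chosen generators and $y$ through the roots of $f_i$, we
get $c$ elements $\rho(x_y^{-1}\gamma(x_y))$ of the form required in
Corollary \ref{relations}. That corollary gives $\varphi:\cF_n\to P$ such
that the epimorphism $\varphi\rho$ is $\Delta$-invariant. It therefore
extends to $\pi_1(Y)$, trivially on the image of the splitting, and defines
the cover. The character dual to $g_k$ is the Kummer class of a unit on $Y$.
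It ramifies at the roots of $f_i$ exactly when $i\in B_k$, so this unit has
the stated form modulo $p$th powers.
\end{proof}

Since $K$ is infinite, there are infinitely many polynomials $f_i$ as above.
Taking $q$ large gives the following.

\begin{Cor}\label{regular}
If $K$ is infinite and $V_K$ is finite, then every finite $p$-group is the
group of a Galois extension of $K(t)$ that is regular over $K$.
\end{Cor}

\begin{Def}
A field $F$ \emph{has collisions} if there is a finite set $A\subseteq F$
such that, for every $u\in F\setminus A$, two of the elements $u-\alpha$
$(\alpha\in A)$ have the same class in $V_F$.
\end{Def}

Clearly $F$ has collisions if $F$ is infinite and $V_F$ is finite.

\begin{Cor}\label{collisions}
Let $F$ be an infinite field containing $\mu_q$. If some group $P$ of type
$q$ does not occur over $F$, then $F$ has collisions.
\end{Cor}

\begin{proof}
If $F$ is algebraic over a finite field, then $V_F$ is finite. Otherwise let
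$K$ be the algebraic closure in $F$ of a global subfield. Then $P$ does not
occur over $K$. If $K$ has an ordering, then $q=2$. So $V_K$ is finite by
Theorem \ref{algebraic}.

Take $n$ from Proposition \ref{cover}, where now $K'=K$. Let $u\in F$, and
suppose that $u-\alpha_1,\dots,u-\alpha_n$, with
$\alpha_i\in K\setminus\{u\}$, are independent modulo $\dot K\dot F^p$. Take
the cover belonging to $f_i=t-\alpha_i$ and specialize at $t=u$. We get a
homomorphism $G_F\to P$ that is onto modulo the Frattini subgroup, hence
onto. This is a contradiction. So for every $u$, the classes of the
$u-\alpha$ with $\alpha\in K\setminus\{u\}$ span a space of dimension less
than $n+d(G_K)$. Any $A\subseteq K$ with $p^{n+d(G_K)}$ elements will do.
\end{proof}

\section{From collisions to valuations}

Until the end of Proposition \ref{product}, $F$ is an infinite field of
finite dimension that has collisions. Let $T\supseteq\dot F^p$ be the
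Kaplansky radical, that is, the group of elements orthogonal to all of
$\dot F$. In the next three lemmas we assume $T\ne\dot F$.

For a subgroup $H\subseteq\dot F$ and a finite set $C\subseteq F$, put
\[ U_H(C)=\{z\in F: 1+cz\in H\text{ for all }c\in C\}. \]
These sets generate a filter $\cN_H$, which is stable under multiplication by
$\dot F$. This construction is due to Koenigsmann [Ko]. When $V_F$ is finite,
Pstr\k{a}gowski ([Ps], \S2) obtains valuations from such filters by combining
the Steinberg relation with Turnwald's use [Tu] of the Hales--Jewett theorem.
We use the same two tools. The following lemma is what makes them available
when $T$ has infinite index.

\begin{Lem}\label{finite}
There is a finite set $W\subseteq\dot F\setminus T$ such that $\cN_H=\cN_T$
for every subgroup $H\supseteq T$ disjoint from $W$.
\end{Lem}

\begin{proof}
Let $A$ be as in the definition of collisions. Each $u\in F\setminus A$
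partitions $A$ according to the cosets $(u-\alpha)T$. Choose $u_0$ for which
the number of parts is largest, and choose $\alpha_0\ne\alpha_1$ in the same
part. Let $W$ consist of those quotients $(u_0-\alpha)/(u_0-\alpha')$,
$\alpha,\alpha'\in A$, that are not in $T$. Put
\[ s_\alpha=\frac1{u_0-\alpha},\quad h=s_{\alpha_0}-s_{\alpha_1},\quad
c_\alpha=\frac{s_\alpha-s_{\alpha_1}}h,\quad c_\infty=-\frac{s_{\alpha_1}}h,\]
and let $C$ consist of $c_\infty$ and the $c_\alpha$.

Let $z\in U_H(C)$ and $u=u_0+z/(h(1+c_\infty z))$. Then
\[ \frac{u-\alpha}{u_0-\alpha}=\frac{1+c_\alpha z}{1+c_\infty z}\in H
\qquad(\alpha\in A). \]
Since $H\supseteq T$ and $H\cap W=\emptyset$, the partition defined by $u$
refines the one defined by $u_0$. By maximality the two coincide, so
$(u-\alpha_0)/(u-\alpha_1)\in T$. As $c_{\alpha_0}=1$ and $c_{\alpha_1}=0$,
this says that $1+z\in T$. By scaling, $U_H(CC')\subseteq U_T(C')$ for all
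finite $C'$. The inclusion $U_T(C')\subseteq U_H(C')$ is clear.
\end{proof}

A subset $B$ of a topological ring is \emph{bounded} if for every
neighborhood $U$ of $0$ there is a neighborhood $U'$ of $0$ with
$U'B\subseteq U$.

\begin{Lem}\label{topology}
The filter $\cN_T$ is the neighborhood filter of $0$ for a nondiscrete
Hausdorff ring topology on $F$, with a bounded neighborhood $U_0=-U_0$. There
are a finite set $A'$ and a bounded set $B$ such that
\begin{equation}\label{covering}
\text{for each $u\in F$ there is $a\in A'\setminus\{u\}$ with }
1/(u-a)\in B.
\end{equation}
\end{Lem}

\begin{proof}
Choose a finite set $C_0\subseteq\dot F$ containing $1$, an element outside
$T$, and for each $w\in W$ an element not orthogonal to $w$. Let $H$ be the
group of elements orthogonal to $C_0$. By Lemma \ref{finite}, $\cN_H=\cN_T$.
Put $U_0=U_T(\{\pm a^{\pm1}:a\in C_0\})$.

Let $z,z'\in U_0$ with $z\ne0$, and let $w=1-zz'$. For $a\in C_0$ we have
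\[ w=s-azs',\qquad s=1+az\in T,\quad s'=1+z'/a\in T. \]
If $w=0$, then $az\in T$ for all $a\in C_0$, contrary to the choice of $C_0$.
So $w\neq0$, and the Steinberg relation gives $(w,az)=(w/s,azs'/s)=0$.
Comparing with the case $a=1$, we find $(w,a)=0$. This proves
$1+U_0U_0\subseteq H$. For finite $C$, the set
$U'=\bigcap_{0\neq c\in C}c^{-1}U_0\in\cN_T$ therefore satisfies
$U'U_0\subseteq U_H(C)$. So $U_0$ is bounded and multiplication is continuous
at $(0,0)$.

Write $\tilde z=z/(1+z)$. The identities
\[ 1+c\tilde z=\frac{1+(c+1)z}{1+z},\qquad
1+z+z'=(1+z)(1+z')(1-\tilde z\tilde z') \]
show first that $\tilde z\to0$ as $z\to0$, and then that $1+z+z'\in T$ for
small $z,z'$. By scaling, addition is continuous at $(0,0)$. Thus we have a
ring topology. It is Hausdorff because $z\notin U_T(\{-1/z\})$.

Now choose a subgroup $H'\supseteq T$ of finite index in $\dot F$ and
disjoint from $W$. By Lemma \ref{finite} there is a finite set
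$C\supseteq\{0,1\}$ with $U_{H'}(C)\subseteq U_0$. By the Hales--Jewett
theorem [HJ] there is $N$ such that every coloring of $C^N$ with
$[\dot F:H']+1$ colors has a monochromatic combinatorial line. Since $F$ is
infinite, there are $\lambda_1,\dots,\lambda_N\in F$ with all nonempty
subsums nonzero. Given $u$, color $(c_i)\in C^N$ by the set
$(u-\sum\lambda_ic_i)H'$. We obtain $a$ and $b\ne0$, from finite sets
independent of $u$, such that the elements $u-a-bc$ $(c\in C)$ have one
color. They are distinct, so they are nonzero, and $-b/(u-a)\in U_{H'}(C)$.
This proves \eqref{covering}, with $B$ the union of the sets $b^{-1}U_0$. As
$C$ may be enlarged at will, it also shows that the topology is not discrete.
\end{proof}

Conditions like \eqref{covering} occur in Johnson's work [Jo] on
intersections of valuation rings. We use two results on normed rings, where
a norm is subadditive and submultiplicative. By a theorem of Cohn [Co], a
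nondiscrete Hausdorff ring topology on a field is defined by a norm if it has
a bounded neighborhood of $0$ consisting of topologically nilpotent elements.
By [Be], Theorem 1.3.1, the spectral radius $\rho(z)=\lim\|z^k\|^{1/k}$ in a
commutative Banach ring is the maximum of $|z|$ over the multiplicative
seminorms $|\cdot|\le\|\cdot\|$.

\begin{Lem}\label{places}
There are finitely many pairwise inequivalent nontrivial absolute values on
$F$, with completions $F_1,\dots,F_r$, such that $T$ contains every element
of $\dot F$ that is a $p$th power in each $F_i$.
\end{Lem}

\begin{proof}
The set $U=\{x:xU_0\subseteq U_0\}$ is a bounded neighborhood of $0$, with
$\pm1\in U$ and $UU\subseteq U$. Choose $\pi\ne0$ such that $\pi(U+U)$,
$\pi B$ and $\pi A'$ lie in $U$. Then $R=\bigcup_k\pi^{-k}U$ is a subring
containing $A'$ and $B$.

By \eqref{covering}, each $u\in F$ has the form $(1+ay)/y$ with $a,y\in R$.
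So the localizations of $R$ at maximal ideals are valuation rings of $F$.
There are fewer than $|A'|$ maximal ideals. Otherwise the Chinese remainder
theorem would give $u\in R$ such that no $u-a$, $a\in A'$, is a unit,
contrary to \eqref{covering}. Since $\dim F<\infty$, it follows that $R$ has
finitely many prime ideals. Hence $R[1/x]=F$ for some $x\neq0$. Replace $\pi$
by $\pi\pi'$, where $0\ne\pi'\in U\cap xU$. Then $R=F$. Every neighborhood of
$0$ contains a set $cU$ with $c\ne0$, and $\pi^kU\subseteq cU$ for large $k$.
So $\pi U$ consists of topologically nilpotent elements, and the topology is
defined by a norm. Let $\hat F$ be the completion.

A multiplicative seminorm $|\cdot|\leq\|\cdot\|$ on $\hat F$ restricts to an
absolute value on $F$ that is bounded on $B$ and satisfies
$|\pi|\le\rho(\pi)<1$. These absolute values fall into fewer than $|A'|$
equivalence classes. Otherwise weak approximation would give $u$ very close
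to each $a\in A'$ for one of them, again contrary to \eqref{covering}. Let
$|\cdot|_1,\dots,|\cdot|_r$ represent the classes.

If $|z|_i\le|\pi|_i^k$ for all $i$, then $\rho(z)\le\rho(\pi)^k$. The norms
of the coefficients $\binom{1/p}j$ grow at most exponentially, since
$p^{2j}\binom{1/p}j$ is an integer of size at most $p^{2j}$. So if $k$ is
large, the binomial series for $(1+z)^{1/p}$ converges in $\hat F$. Then the
neighborhood $(1+z)T$ of $1+z$ meets $\dot F^p$, and hence $1+z\in T$. The
lemma now follows by weak approximation.
\end{proof}

\begin{Prop}\label{product}
There are completions $F_1,\dots,F_r$ of $F$ $(r\geq0)$ and a free pro-$p$
group $\cF$ such that the natural maps $G_{F_i}\to G_F$ extend to an
isomorphism from the free pro-$p$ product,
\[ G_{F_1}*\dots*G_{F_r}*\cF\ \cong\ G_F. \]
\end{Prop}

\begin{proof}
If $T=\dot F$, then $H^2(G_F)=0$ and $G_F$ is free. Otherwise take the $F_i$
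from Lemma \ref{places}. The map $V_F\to\bigoplus V_{F_i}$ is onto. For
$a\in V_{F_i}$, let $\hat a\in\dot F$ have class $a$ in $V_{F_i}$ and trivial
class in the other $V_{F_j}$. It is unique modulo $T$.

Given $x_j\in F_j\setminus\{0,1\}$ for all $j$, weak approximation gives
$x\in F$ such that $x$ and $1-x$ have the classes of $x_j$ and $1-x_j$ in
each $V_{F_j}$. Taking $x_j=a\epsilon^p$ or $x_j=1-a\epsilon^p$ with
$\epsilon$ small, we can make this pair of classes equal to $a,1$ or to
$1,a$, for any $a$. The relation $(x,1-x)=0$ now has two consequences. First,
$(\hat a,\hat b)=0$ for $a\in V_{F_i}$ and $b\in V_{F_j}$ with $i\ne j$.
Second, the bilinear map $a,b\mapsto(\hat a,\hat b)$ on $V_{F_i}$ satisfies
the Steinberg relation, so it defines $\lambda_i:H^2(G_{F_i})\to H^2(G_F)$.
It follows that $\sum\lambda_i\circ\operatorname{res}_i$ is the identity on
symbols. Thus $H^2(G_F)\to\bigoplus H^2(G_{F_i})$ is injective.

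Choose a free pro-$p$ group $\cF$ and a map $\cF\to G_F$ for which
$V_F\to\bigoplus V_{F_i}\oplus H^1(\cF)$ is bijective. The resulting map from
the free product to $G_F$ is bijective on $H^1$ and injective on $H^2$. It
is therefore an isomorphism.
\end{proof}

It remains to examine the completions with residue characteristic $p$.

\begin{Lem}\label{wild}
Let $L$ be complete for a nonarchimedean absolute value with residue
characteristic $p$. Suppose some finite $p$-group does not occur over $L$.
Then $L$ is a finite extension of $\Q_p$, or $G_L$ is free.
\end{Lem}

\begin{proof}
Fix a nonprincipal ultrafilter on the positive integers. Let $L'$ be the ring
of bounded sequences in $L$ modulo those tending to $0$ along the
ultrafilter. It is a complete valued field; call its residue field $\kappa'$.
It is also the residue field of a henselian valuation on the ultrapower of
$L$. So a finite group that occurs over $L'$ or $\kappa'$ occurs over the
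ultrapower, and hence over $L$. The maximal pro-$p$ Galois group of
$\kappa'$ is free, because $\cha\kappa'=p$. Therefore $H^1(\kappa',\Fp)$ is
finite.

Suppose first that the value group is discrete. We must show that the residue
field $\kappa$ of $L$ is finite. If it is not, then
$\kappa_0=\bigcap_j(\kappa')^{p^j}$ is infinite, since it contains the class
of $(a_i^{p^i})_i$ for all $a_i\in\kappa$. It is perfect and algebraically
closed in $\kappa'$. The fraction field of the Witt ring of vectors
$W(\kappa_0)$ embeds in $L'$. Its algebraic closure $L_0$ in $L'$ is a finite
totally ramified extension containing $\mu_p$. The first quotient of the
filtration on principal units is $\kappa_0$, and this shows that $V_{L_0}$ is
infinite. On the other hand, $\Br(L_0)[p]\cong H^1(\kappa_0,\Fp)$ is finite
([Se], XII, \S3). By Corollary \ref{few}, every finite $p$-group occurs over
$L_0$, hence over $L'$. This is a contradiction.

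Suppose now that the value group is dense, and let $\cO$ be the valuation
ring. If the $p$th power map on $\cO/p$ is onto, then $L$ is perfectoid. Its
absolute Galois group is then that of a field of characteristic $p$ ([Sc],
Theorem 3.7), and $G_L$ is free. Assume that the map is not onto. Then there
is $a\in\cO$ with
\[ \delta=\inf_{b\in L}|a-b^p|>|p|. \]
For otherwise, fixing $\varpi$ with $|p|<|\varpi|^p<1$, we could expand each
element of $\cO$ as
$\sum_j\varpi^{pj}b_j^p\equiv(\sum_j\varpi^jb_j)^p\pmod p$.

Given real numbers $1<s<s'$, choose $c$ with $s<\delta/|c|^p<s'$, and then
$b_0\in\cO$ with $|a-b_0^p|<s'|c|^p$. The element $y=(a-b_0^p)/c^p$ satisfies
\[ |y|<s',\qquad |y-b^p|>s\quad\text{for all }b\in L. \]
Indeed, $|a-b_0^p-(bc)^p|\geq\delta$. This is clear if $|bc|>1$, and
otherwise follows from $b_0^p+(bc)^p\equiv(b_0+bc)^p\pmod p$.

Let $s_{ji}=\exp((2-1/j)/i)$, and let $y_{ji}$ be such an element for
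$s=s_{ji}$ and $s'=s_{j+1,i}$. The sequence $(y_{ji})_i$ defines an element
$y_j\in\kappa'$. Since $H^1(\kappa',\Fp)$ is finite, there is a relation
$y_h+\sum_{j<h}e_jy_j=x^p-x$ in $\kappa'$, with $e_j\in\Z$. So for some $i$
and some $x_i\in L$,
\[ \Big|y_{hi}+\sum_{j<h}e_jy_{ji}-x_i^p+x_i\Big|<1. \]
This forces $|x_i|^p<\exp(2/i)$, hence $|x_i|<s_{hi}$. It follows that
$|y_{hi}-x_i^p|\le s_{hi}$, a contradiction.
\end{proof}

\section{Main Theorems}

Let $v_1,\dots,v_m$ be valuations on $F$, possibly trivial, with value groups
$\Gamma_j$. We write $V_F(v_1,\dots,v_m)$ for the kernel of
$V_F\to\bigoplus_j\Gamma_j/p\Gamma_j$.

\begin{Prop}\label{induction}
Let $F$ contain $\mu_q$, with $\dim F<\infty$. Suppose that a group $P$ of
type $q$ does not occur over $F$. Then $V_F$ is finite. Moreover, there are
valuations $v_1,\dots,v_m$ on $F$ $(m\geq 0)$ and an epimorphism
$G_F\to H_1*\dots*H_m$ such that
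\begin{enumerate}
\item each $H_j$ maps onto $\Z/q\Z$ and has $\dim H^2(H_j)\le1$,
\item $\dim V_F(v_1,\dots,v_m)\le\sum_jd(H_j)$.
\end{enumerate}
\end{Prop}

\begin{proof}
We use induction on $\dim F$. If $\dim F=0$, then $G_F$ is trivial or $\Z_p$,
and the claim is clear. Otherwise Corollary \ref{collisions} and Proposition
\ref{product} give
\[ G_F\cong G_{F_1}*\dots*G_{F_r}*\cF,\qquad
V_F\cong\bigoplus_iV_{F_i}\oplus H^1(\cF). \]
No factor maps onto $P$. It suffices to treat each nontrivial factor
separately, restrict the valuations obtained to $F$, and add the
inequalities.

Consider $\cF$, or a factor $G_{F_i}$ where $F_i$ is archimedean or has
residue characteristic $p$. Its $H^2$ has dimension at most $1$, by Lemma
\ref{wild} and local class field theory. So it is finitely generated, by
Corollary \ref{few}. It maps onto $\Z/q\Z$, by Kummer theory in the case of
$G_{F_i}$. We take the factor itself as one $H_j$, with the trivial
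valuation.

Every other $F_i$ has a residue field $\kappa$ of characteristic not $p$. We
have $\mu_q\subseteq\kappa$ and $\dim\kappa<\dim F$, and $P$ does not occur
over $\kappa$. By induction and \eqref{tame}, $V_{F_i}$ is finite. If
$V_\kappa=0$, we take one group $H_j=\Z_p$, with the valuation of $F_i$. If
$V_\kappa\ne0$, induction provides a nonempty family of groups $H_j$ and
valuations $w_j$ for $\kappa$. We keep the groups and compose each $w_j$ with
the valuation of $F_i$. By \eqref{tame}, the kernel in $V_{F_i}$ of the
composite valuations is the kernel in $V_\kappa$ of the $w_j$.
\end{proof}

Let $P_n$ be the largest quotient of class at most $2$ of the free product
of $n$ groups of order $p$. It is a finite group of type $p$, and $P_2$ is
the Heisenberg group of order $p^3$ (the dihedral group if $p=2$). If $P_n$
occurs over $F$, then the characters dual to its generators are independent
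in $V_F$. They are pairwise orthogonal, because each pair lifts to $P_2$.

\begin{Thm}\label{main}
Let $F$ be a field containing a primitive $q$th root of unity. The following
are equivalent.
\begin{enumerate}
\item Some finite $p$-group of type $q$ is not a Galois group over $F$.
\item There is a bound on the size of linearly independent sets of pairwise
orthogonal classes in $\dot F/\dot F^p$.
\item There are finitely many valuations on $F$, with value groups
$\Gamma_j$, such that
$\dot F/\dot F^p\to\bigoplus_j\Gamma_j/p\Gamma_j$ has finite kernel.
\end{enumerate}
\end{Thm}

\begin{proof}
(2) $\Rightarrow$ (1): The group $P_n$ does not occur for large $n$.

(3) $\Rightarrow$ (2): For a valuation $v$ with value group $\Gamma$, the
pairing $v(a)\wedge v(b)\in\bigwedge^2(\Gamma/p\Gamma)$ satisfies the
Steinberg relation. So pairwise orthogonal classes span at most a line in
$\Gamma/p\Gamma$. If $v_1,\dots,v_m$ are as in (3), such classes therefore
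span a subspace of $V_F$ of dimension at most $m+\dim V_F(v_1,\dots,v_m)$.

(1) $\Rightarrow$ (3): Suppose $P$ is of type $q$ and does not occur. Put
$d=d(P)$ and $C=d\cdot n(P,1)$. Let $K$ be a relatively algebraically closed
subfield of $F$ of finite dimension. Proposition \ref{induction} applies to
$K$. We have $m<d$, because the free product of $d$ copies of $\Z/q\Z$ maps
onto $P$. We have $d(H_j)<n(P,1)$ by Corollary \ref{few}. After adding
trivial valuations, we obtain $d$ valuation rings
$\cO_{1,K},\dots,\cO_{d,K}$ of $K$ whose kernel in $V_K$ has dimension at
most $C$.

The fields $K$ form a directed set with union $F$. Choose an ultrafilter on
this set containing $\{K:x\in K\}$ for each $x\in F$. Then
\[ \cO_j=\{x\in F:x\in\cO_{j,K}\text{ for almost all }K\} \]
is the ring of a valuation $v_j$ on $F$. If $a\in\dot F^p\cO_j^\times$, then
$a\in\dot K^p\cO_{j,K}^\times$ for almost all $K$. Hence any $C+1$ elements
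representing classes in $V_F(v_1,\dots,v_d)$ are dependent in some $V_K$, and
so in $V_F$. This proves (3).
\end{proof}

\begin{Cor}
Let $F$ contain $\mu_q$ and have finite transcendence degree over its prime
field. If $\dot F/\dot F^p$ is infinite, then every finite $p$-group of type
$q$ is a Galois group over $F$.
\end{Cor}

\begin{proof}
This is the first assertion of Proposition \ref{induction}.
\end{proof}

\begin{Cor}
Let $P$ be of type $q$ and let $Q$ be a finite group. Suppose that $P$ occurs
over each field $K\supseteq\mu_q$ with $V_K$ finite over which $Q$ occurs.
Then $P$ occurs over each field $F\supseteq\mu_q$ over which $Q$ occurs.
\end{Cor}

\begin{proof}
If $Q$ occurs over $F$, it occurs over a relatively algebraically closed
subfield $K$ of finite dimension. If $P$ did not occur over $F$, it would not
occur over $K$, and $V_K$ would be finite by Proposition \ref{induction}.
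\end{proof}

For the fields $K$ in this corollary, $G_K$ is of elementary type by [Ps],
Theorem 1.3.

\begin{Thm}\label{hilbert}
Let $F$ be a Hilbertian field containing a primitive $p$th root of unity, and
let $P$ be a finite $p$-group. If $p=2$ and $\cha F=0$, assume that the field
of algebraic numbers in $F$ has only finitely many orderings (for instance,
that $\sqrt{-1}\in F$), or that $P$ is generated by involutions. Then $P$ is
a Galois group over $F$.
\end{Thm}

\begin{proof}
A Hilbertian field is not algebraic over a finite field. Let $K$ be the
algebraic closure in $F$ of a global subfield. If $V_K$ is infinite, then $P$
occurs over $K$ by Theorem \ref{algebraic}, and hence over $F$. If $V_K$ is
finite, then $P$ occurs over $F(t)$ by Corollary \ref{regular}, and hence
over $F$ by specialization.
\end{proof}

\begin{remark}
Some restriction on the groups in Theorem \ref{main} is necessary. The field
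of totally real algebraic numbers does not satisfy (3) for $p=2$, yet it is
Pythagorean and so has no cyclic quartic extension. We do not know whether
the words ``of type $q$'' can be dropped when $\mu_{2p}\subseteq F$, nor
whether Theorem \ref{hilbert} holds without its hypotheses on roots of unity
and orderings.
\end{remark}

\section{The case $\mu_{p^\infty}\subseteq F$}

In this case the results of section 6 apply to every finite $p$-group. Let
$\cE$ be the smallest class of pro-$p$ groups that contains the trivial group
and is closed under the operations $G*G'$ and $\Z_p\times G$. Equivalently, a
group in $\cE$ has as generators the vertices of a finite rooted forest, and
its relations say that each vertex commutes with its ancestors. The next
statement is a special case of [Ps], Theorem 1.3, and we include the short
deduction from section 5.

\begin{Prop}\label{forest}
If $\mu_{p^\infty}\subseteq K$, $\dim K<\infty$ and $V_K$ is finite, then
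$G_K\in\cE$.
\end{Prop}

\begin{proof}
The field $K$ is infinite and has collisions, so Proposition \ref{product}
applies. The archimedean factors are trivial. Those of residue characteristic
$p$ are free, by Lemma \ref{wild}. The others have the form
$\Z_p^s\times G_\kappa$ by \eqref{tame}, and $G_\kappa\in\cE$ by induction on
the dimension.
\end{proof}

\begin{Thm}\label{classes}
For a class $\mathcal C$ of finite $p$-groups, the following are equivalent.
\begin{enumerate}
\item $\mathcal C$ is the class of finite $p$-groups that occur over some
field containing $\mu_{p^\infty}$.
\item There is a sequence of epimorphisms $G_1\leftarrow G_2\leftarrow\cdots$
between groups in $\cE$ such that $\mathcal C$ consists of the finite
quotients of the $G_i$.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) $\Rightarrow$ (2): If $\mathcal C$ contains all finite $p$-groups, take
$G_i=\cF_i$. Otherwise choose relatively algebraically closed subfields
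$K_1\subseteq K_2\subseteq\cdots$ of finite dimension such that each group in
$\mathcal C$ occurs over some $K_i$. By Propositions \ref{induction} and
\ref{forest}, we may take $G_i=G_{K_i}$.

(2) $\Rightarrow$ (1): Each group in $\cE$ has the form $G_K$ with
$\mu_{p^\infty}\subseteq K$, because both operations defining $\cE$ preserve
realizability together with the cyclotomic character ([Ef], \S3). Write
$G_i=G_{K_i}$, and let $F$ be a nonprincipal ultraproduct of the $K_i$. A
finite group occurs over $F$ exactly when it occurs over almost all $K_i$.
For a $p$-group this means that it belongs to $\mathcal C$.
\end{proof}

\begin{Thm}\label{auto}
Let $\mu_{p^\infty}\subseteq F$ and $n\geq1$. The following are equivalent.
\begin{enumerate}
\item $P_n$ is a Galois group over $F$.
\item $\dot F/\dot F^p$ contains $n$ independent pairwise orthogonal classes.
\item Every finite $p$-group generated by $n$ elements is a Galois group
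over $F$.
\end{enumerate}
\end{Thm}

\begin{proof}
Only (2) $\Rightarrow$ (3) remains to be shown. We may assume that some
finite $p$-group does not occur over $F$. Choose a relatively algebraically
closed subfield $K$ of finite dimension over which the $n$ classes are
defined and orthogonal. Then $G_K\in\cE$ by Propositions \ref{induction} and
\ref{forest}. Since $(a,a)=(a,-1)=0$ for all $a$, the cup product vanishes on
the span of the classes. It is therefore enough to prove the following: if
$G\in\cE$ and the cup product vanishes on a subspace $I\subseteq H^1(G)$,
then $G$ maps onto a free pro-$p$ group of rank $\dim I$.

We use induction on the construction of $G$. If $G=G'*G''$, the cup product
vanishes on the projections $I'$ and $I''$ of $I$, and
$\dim I\le\dim I'+\dim I''$. Now let $G=\Z_p\times G'$. If
$I\subseteq H^1(G')$, we pass to $G'$. Otherwise $I$ contains an element
$\tau+a$, with $0\ne\tau\in H^1(\Z_p)$ and $a\in H^1(G')$. By the K\"unneth
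formula, $(\tau+a)\cup b\ne0$ for every nonzero $b\in H^1(G')$. So
$\dim I=1$, and the quotient $\Z_p$ suffices.
\end{proof}

\end{document}
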